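\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\cali}[1]{\mathscr{#1}}
\newcommand{\PP}{\mathbb P}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Lip}{\operatorname{Lip}}

\title{Exponential equidistribution in every codimension for endomorphisms of $\mathbb P^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Dinh--Sibony equidistribution conjecture, with exponential speed. For any endomorphism of $\PP^k$ of degree $d\ge2$, the normalized preimages of a subvariety of codimension $p$ which meets the totally invariant sets properly converge exponentially fast to the Green $(p,p)$-current. For each $\lambda>1$, the speed is $O((\lambda/d)^n)$ for Zariski generic subvarieties.
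\end{abstract}

\section{Introduction}

Consider a holomorphic map $f:\PP^k\to\PP^k$ of algebraic degree $d\ge2$. Its Green current is $T=\lim d^{-n}(f^n)^*\omega$, where $\omega$ is the Fubini--Study form of mass $1$. An analytic set $E$ is \emph{totally invariant} if $f^{-1}(E)=E$. The irreducible components of such sets form a finite family $\cali X$, which contains $\PP^k$ \cite{DS08}. An analytic set $H$ of pure codimension $p$ meets an irreducible set $Y$ \emph{properly} if $H\cap Y$ is empty or has dimension $\dim Y-p$. The following is Conjecture 1.4 of Dinh and Sibony \cite{DS08}.

\begin{conjecture}\label{conj}
If $H$ has pure codimension $p$ and meets each element of $\cali X$ properly, then $d^{-pn}(f^n)^*[H]$ converges to $\deg(H)\,T^p$.
\end{conjecture}

A second form of their conjecture \cite[Conjecture 1.1]{Ta} asks for exponential convergence when $H$ is Zariski generic. We prove both forms, for all $f$ and all $1\le p\le k$.

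\begin{theorem}\label{thA}
There is $\theta<1$, depending only on $f$, with the following property. Let $S$ be a positive closed $(p,p)$-current of mass $1$ and assume one of these conditions:
\begin{itemize}
\item[(a)] $S=[H]/\deg H$, where $H$ meets each element of $\cali X$ properly;
\item[(b)] $p=1$, and the potential of $S$ is not identically $-\infty$ on any minimal element of $\cali X$;
\item[(c)] $\cali X=\{\PP^k\}$.
\end{itemize}
Then, for $0<\beta\le2$ and every test form $\Phi$ of class $\cali C^\beta$,
$$|\langle d^{-pn}(f^n)^*S-T^p,\Phi\rangle|\le C\|\Phi\|_{\cali C^\beta}\,\theta^{n\beta/2}.$$
The constant $C$ is independent of $n$ and $\Phi$, and in case (c) also of $S$.
\end{theorem}

Finitely many further conditions on $H$ give a nearly optimal rate.

\begin{theorem}\label{thB}
For $1<\lambda<d$ there is a finite family $\cali B_\lambda$ of periodic irreducible analytic sets such that, if $H$ has pure codimension $p$ and meets each of them properly, then for $0<\beta\le2$
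$$|\langle d^{-pn}(f^n)^*[H]-\deg(H)T^p,\Phi\rangle|\le C\|\Phi\|_{\cali C^\beta}\Big(\frac\lambda d\Big)^{n\beta/2},$$
with $C$ independent of $n$ and $\Phi$.
\end{theorem}

For $\beta=2$, the preimages of $2$ under $z\mapsto z^d$ show that no rate better than $d^{-n}$ holds in general. The rate of Theorem \ref{thB} can fail under the hypothesis of Theorem \ref{thA}: on $\PP^1$, a fixed point of local degree $d-1\ge2$ keeps an atom of mass $(1-1/d)^n$ in the Fatou set. We do not determine the best $\theta$.

In dimension one, equidistribution is due to Brolin \cite{Br}, Lyubich \cite{Ly} and Freire--Lopes--Ma\~n\'e \cite{FLM}; see Hao--Ji \cite{HJ} for recent sharper rates. Dinh and Sibony proved Conjecture \ref{conj} for $p=k$ \cite{DS03} and $p=1$ \cite{DS08}, after work of Forn\ae ss--Sibony \cite{FS}, Briend--Duval \cite{BD} and Favre--Jonsson \cite{FJ}. Theorem \ref{thB} is due to Dinh--Sibony \cite{DS10} for $p=k$ and to Taflin \cite{Ta} for $p=1$. Taflin also treats $(1,1)$-currents; case (b) above weakens his hypothesis, at the cost of a slower exponential rate. For $1<p<k$, convergence was known for generic maps \cite{DS09}. Ahn \cite{A1,A2} obtained it for currents which are smooth, or have bounded super-potentials, near a certain invariant set. His condition excludes the subvarieties which meet that set. The structure of totally invariant sets is studied in the recent preprints \cite{LM,MY}. We do not use them, and we allow these sets to be singular.

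As in \cite{DS09,DS10,A1}, we compare a current with its images under automorphisms very close to the identity. This works away from a set where the multiplicities of $f^n$ are large. In general $H$ has to meet that set, and a definite part of the mass of $f^{-n}(H)$ may come from near the intersection. We therefore proceed in two steps. First, we show that the normalized pull-backs have exponentially small density along every positive closed current of bidimension $(p-1,p-1)$. Then we deduce convergence. For $p=1$ these densities are Lelong numbers, whose role is familiar from \cite{FJ,Gu,DS08}. The first step is an induction on the dimension of the current, modelled on Teissier's inequalities between mixed multiplicities. Its point is that the density estimate remains true for hypersurface sections of $H$, although these need not equidistribute.

Sections \ref{sL}--\ref{sE} contain the tools. Theorems \ref{thA} and \ref{thB} are proved in Sections \ref{sA} and \ref{sB}. By interpolation \cite[\S2.1]{DS09}, it is enough to take $\beta=2$.

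Here is our notation. Positive means strongly positive, and $\omega=dd^c\log\|z\|$. On currents of bidegree $(j,j)$ we put $L=d^{-j}f^*$. For $Y\subset\PP^k$ we put
$$Y(t)=\{x\in\PP^k:\ \dist(x,Y)<e^{-t}\},\qquad \varnothing(t)=\varnothing.$$
The letters $C,A$ denote large constants whose values may change at each occurrence. They may depend on $f$ and on fixed analytic sets and parameters, but never on the times $m,n\ge1$ or the scales $t,\tau,a\ge1$. The disc of radius $r$ in $\mathbb C$ is $\Delta_r$.

\section{Lojasiewicz inequalities and multiplicities}\label{sL}

We use Lojasiewicz's inequality in the following form \cite{BM}: if $u,v\ge0$ are continuous semi-algebraic functions on a compact semi-algebraic set and $\{u=0\}\subset\{v=0\}$, then $v\le Cu^{1/C}$. For a finite open morphism $G$ of projective varieties and a connected set $K$, it gives
\begin{equation}\label{crude}
\dist(y,G^{-1}(b))\le C\dist(G(y),b)^{1/C},\quad \diam K\le C(\diam G(K))^{1/C}.
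\end{equation}
Iterate this for $G=f$ and apply it to the components of the preimage of a ball. We get, for every Lipschitz function $\gamma$,
\begin{equation}\label{crude2}
|\langle L^n\delta_x-L^n\delta_{x'},\gamma\rangle|\le C\Lip(\gamma)\dist(x,x')^{1/A^n}.
\end{equation}
Likewise, $f^{-n}(X(A^nt))\subset X(t)$ if $X$ is totally invariant.

\begin{lemma}\label{schwarz}
Let $w$ be a ramified covering of degree $\mu$ from a normal space $D$ onto a ball of radius $r$ and center $0$ in $\mathbb C^l$. Let $\zeta$ be holomorphic on $D$ with $|\zeta|\le1$. If $K\subset\{\|w\|\le\epsilon r\}$ is connected, then $\diam\zeta(K)\le4\mu\epsilon^{1/\mu}$.
\end{lemma}
\begin{proof}
For $y\in K$, the holomorphic function $b\mapsto\prod_{w(z)=b}(\zeta(z)-\zeta(y))$ is bounded by $2^\mu$ and vanishes at $w(y)$. By Schwarz's lemma its modulus at $0$ is at most $2^\mu\epsilon$. So $\zeta(K)$ lies in the $\mu$ discs of radius $2\epsilon^{1/\mu}$ centered on $\zeta(w^{-1}(0))$.
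\end{proof}

Let $Y$ be irreducible of dimension $l$ with $f(Y)=Y$. Embed its normalization $\widetilde Y$ in a projective space, and let $g:\widetilde Y\to\widetilde Y$ be the lift of $f$. It is finite, open, and of degree $d^l$. Fix a linear projection $\pi=\pi_Y$ onto $\PP^l$ whose center misses $Y$. A point of $\widetilde Y$ is said to lie in a subset of $\PP^k$ if its image does.

In the next lemma, the set $E$ is a variant of those of Favre \cite{Fa} and Dinh \cite{Di}. The use of tuples in a fiber comes from \cite[\S3]{Ta}.

\begin{lemma}\label{loja}
For $\delta>1$ there are an analytic set $E=E_Y\subsetneq Y$ with $f(E)=E$ and a constant $C$ with the following property. Let $t\ge n+1$ and let $K\subset\widetilde Y$ be connected, with
$$g^n(K)\not\subset E(t),\qquad \diam g^n(K)\le\exp(-C\delta^nt).$$
Then $\diam K\le e^{-t}$, and $g^n$ is at most $C\delta^n$-to-one on $K$.
\end{lemma}
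\begin{proof}
Fix $1<\delta_0<\delta$. The local degree $\kappa_j$ of $g^j$ is a multiplicative cocycle and is Zariski upper semi-continuous. By Noetherianity, the proper analytic set $Z=\bigcap_{j\ge1}\{\kappa_j\ge\delta_0^j\}$ is a finite intersection. As $\kappa_j$ is an integer, there is $1\le\delta_1<\delta_0$ such that each $y\notin Z$ satisfies $\kappa_j(y)\le\delta_1^j$ for some bounded $j\ge1$. Cutting orbits into such blocks, we find $\kappa_n(y)\le C\delta_1^n$ if $y,\dots,g^{n-1}(y)\notin Z$.

It follows that each point of $Z$ returns to $Z$. By Baire's theorem, each component of $Z$ is mapped into $Z$ by an iterate, so $Z'=\bigcup_{j\ge0}g^j(Z)$ is a proper analytic set. The decreasing sequence $g^j(Z')$ is stationary. Let $E$ be the image in $Y$ of its limit. Then $\kappa_n(y)\le C\delta_1^n$ whenever $g^n(y)\notin E$.

Choose $G=g^N$ and an integer $s\ge2$ such that $\kappa_N\le s$ off $G^{-1}(E)$ and $\mu:=s\deg Y\le\delta^N$. Consider the closure of the set of $(s+1)$-tuples of distinct points with the same image under $G$. A tuple of diameter $0$ in this closure lies over $E$. By Lojasiewicz's inequality, a tuple over a point outside $E(2t)$ has diameter at least $e^{-Ct}$.

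Suppose that $G(y)\notin E(t)$. Let $D$ be the component containing $y$ of the preimage under $\pi\circ G$ of the ball of center $\pi G(y)$ and radius $e^{-C_1t}$. For $C_1$ large, \eqref{crude} and the last paragraph show that $G$ is at most $s$-to-one on $D$. So $\pi\circ G$ has degree at most $\mu$ on $D$. For connected $K\ni y$, Lemma \ref{schwarz} gives
$$\diam K\le e^{C_2t}(\diam G(K))^{1/\mu},$$
this being trivial if $K\not\subset D$. Moreover, $G$ is at most $s$-to-one on $K$ if $\diam G(K)\le e^{-C_2t}$.

Now let $K$ be as in the statement. Since $f$ is Lipschitz, $f(E)=E$ and $t\ge n$, no $g^j(K)$ with $j\le n$ is contained in $E(C_3t)$. Going backwards, we obtain
$$\log\diam g^{n-jN}(K)\le2C_2C_3t+\mu^{-j}\log\diam g^n(K)\le(2C_2C_3-C)t.$$
Both assertions follow for $C$ large. The remaining iterates, fewer than $N$, are handled by \eqref{crude}.
\end{proof}

\begin{corollary}\label{fine}
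Suppose that $Y$ is totally invariant and $t\ge n+1$. Let $B\subset\widetilde Y$ be connected, with $B\not\subset E(t)$ and $\diam\pi(B)\le\exp(-C\delta^nt)$. Then
$$|\langle L^n\delta_x-L^n\delta_{x'},\gamma\rangle|\le C\Lip(\gamma)e^{-t}\qquad\text{for }x,x'\in B.$$
\end{corollary}
\begin{proof}
The generic multiplicity of $f$ along $Y$ is $d^{k-l}$. So $L^n\delta_x$ is the image of $d^{-ln}(g^n)^*\delta_x$ for generic $x\in\widetilde Y$, and for all $x$ by continuity. We may assume that $B$ is open. Each component of $g^{-n}(B)$ is then a ramified covering of $B$. Its diameter is at most $e^{-t}$, by \eqref{crude} for $\pi$ and Lemma \ref{loja}.
\end{proof}

\section{Currents and potential estimates}\label{sC}

The operator $L$ is well defined and continuous on positive closed currents, and preserves their mass \cite{DS07}. It commutes with the product by positive closed $(1,1)$-currents with continuous potentials. We denote by $\cali T_t$ the set of positive currents $\omega+dd^cv$ with $v$ continuous and $|v|\le t$.

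For a small traceless matrix $\xi$, let $\sigma_\xi$ be the automorphism with matrix $1+\xi$. Fix a smooth radial probability measure $\rho$ supported near $\xi=0$, and put
$$S^{(a)}=\int(\sigma_{e^{-a}\xi})_*S\,d\rho(\xi).$$
This form is smooth and $\|S^{(a)}\|_\infty\le e^{Ca}\|S\|$. The same holds with pull-backs \cite[\S2.1]{DS09}.

Let $S$ be positive closed of bidimension $(r,r)$ and let $\dim Y<r$. By Lelong's inequalities, $Y(t)$ is covered by $C\deg(Y)e^{2(r-1)t}$ balls of radius $e^{-t}$, each of mass at most $Ce^{-2rt}\|S\|$. Hence, with $C$ depending only on $k$,
\begin{equation}\label{thin}
\|S\|_{Y(t)}\le C\deg(Y)\,e^{-2t}\|S\|.
\end{equation}

If $Y\ne\varnothing,\PP^k$ is defined by a tuple $h$ of polynomials of degree $e$, put $u_Y=e^{-1}\log(\|h(z)\|/\|z\|^e)$. We normalize $h$ so that $u_Y\le0$. This function is $\omega$-psh, and is comparable to $\log\dist(\cdot,Y)$ near $Y$.

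\begin{lemma}\label{cut}
There are smooth functions $0\le\chi_{Y,t}\le1$, supported in $Y(t)$ and equal to $1$ on $Y(Ct)$, such that $\pm dd^c\chi_{Y,t}$ and $d\chi_{Y,t}\wedge d^c\chi_{Y,t}$ are bounded by $C\Theta/t$ for a K\"ahler form $\Theta\in\cali T_{Ct}$.
\end{lemma}
\begin{proof}
Constants work for $Y=\varnothing,\PP^k$. Otherwise let $t'=C_1t$ with $C_1$ large. Take $\chi_{Y,t}=\vartheta(u_Y/t')$, where $\vartheta=1$ on $(-\infty,-2]$ and $\vartheta=0$ on $[-1,0]$. Take $\Theta=\omega+t'dd^c\alpha(u_Y/t')$, where $\alpha$ is smooth, convex and constant near $-\infty$, with $0\le\alpha'\le1/2$ and with $\alpha',\alpha''>0$ on $[-2,-1]$.
\end{proof}

We now define a finite scale version of the densities of \cite{DS18}. The integer $p$ is fixed from now on. On $\PP^k\times\PP^k$ put
$$\phi=\log\frac{\|x\wedge y\|}{\|x\|\|y\|},\qquad\Omega=2(\omega_x+\omega_y).$$
Let $\vartheta$ be smooth and convex, zero on $(-\infty,-1]$ and equal to the identity on $[1,\infty)$. For $\tau\ge2$ put $\phi_\tau=\vartheta(\phi+\tau)-\tau$ and $\Omega_\tau=\Omega+dd^c\phi_\tau$. Then $-\tau\le\phi_\tau\le0$ and
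$$\Omega/2\le\Omega_\tau\le C\dist(x,y)^{-2}\Omega.$$
Let $R$ be positive closed of bidimension $(p-1,p-1)$ and mass $1$. For $q\ge0$ and $w=q+p-1$, integration in $y$ defines smooth positive $(q,q)$-forms
$$\Gamma_q^\tau=\frac1\tau\int_y|\phi_\tau|\sum_{j=0}^w\Omega_\tau^j\wedge\Omega^{w-j}\wedge R(y),\qquad P_q^\tau=\int_y\Omega_\tau^w\wedge R(y).$$
Set $\Gamma_{-1}^\tau=0$. For $S$ positive closed of bidimension $(q,q)$, define
$$N_\tau(S)=\sup_R\langle S,\Gamma_q^\tau\rangle.$$
All constants below are independent of $R$.

\begin{lemma}\label{gamma}
We have $\|\Gamma_q^\tau\|_{\cali C^2}\le e^{C\tau}$, and:
\begin{itemize}
\item[(i)] $\Gamma_q^\tau\le CP_q^\tau$, and $P_q^\tau=b_q\omega^q-\tau dd^c\Gamma_{q-1}^\tau$ for a constant $b_q>0$;
\item[(ii)] $\Gamma_q^\tau\le C(2\Gamma_q^{\tau'}+P_q^\tau-P_q^{\tau'})$ if $\tau\ge\tau'\ge2$;
\item[(iii)] $\int_X\Gamma_q^\tau\wedge\omega^{l-q}\le C/\tau$ if $X$ has pure dimension $l\ge q+p$.
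\end{itemize}
In particular, $N_\tau(S)\le C\|S\|$, and $N_\tau(S)\le CN_{\tau'}(S)$ for $\tau\ge\tau'$.
\end{lemma}
\begin{proof}
The norm bound is clear. Assertion (i) follows from $\Omega\le2\Omega_\tau$ and the factorization of $\Omega_\tau^w-\Omega^w$. For (ii), it suffices to check that
$$\frac{|\phi_\tau|}\tau\Omega_\tau^w\le2\frac{|\phi_{\tau'}|}{\tau'}\Omega_{\tau'}^w+\Omega_\tau^w-\Omega_{\tau'}^w.$$
Where $\phi>1-\tau'$ this holds because $\phi_\tau=\phi_{\tau'}$. Elsewhere it holds because $2|\phi_{\tau'}|\ge\tau'$. For (iii), we have $w<l$, so $|\phi|\dist(\cdot,y)^{-2w}$ is integrable on $X$, uniformly in $y$. The last assertions follow by Stokes' theorem.
\end{proof}

The next lemma refines the logarithmic bound for super-potentials in \cite{DS09}.

\begin{lemma}\label{green}
Let $S$ be a positive closed $(p,p)$-current of mass $1$. Let $\Psi$ be a real $(k-p,k-p)$-current with $dd^c\Psi=b(R^+-R^-)$, where $b\ge0$ and $R^\pm$ are positive closed of mass $1$. Let $a\ge2$. Suppose either that $S$ is smooth with $\|S\|_\infty\le e^a$, or that $\Psi,R^\pm$ are smooth with $\|R^\pm\|_\infty\le e^a$. Then
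$$|\langle S-\omega^p,\Psi\rangle|\le Cb\,(1+aN_a(S))\le Cba.$$
\end{lemma}
\begin{proof}
By \cite{BGS}, see also \cite[\S2.3]{DS09}, there are smooth real $(k-1,k-1)$-forms $\eta_1,\eta_2$ on the blow-up of the diagonal such that the direct image $\mathcal K$ of $\phi\eta_1+\eta_2$ satisfies
$$dd^c\mathcal K=[x=y]-\sum_j\omega_x^j\wedge\omega_y^{k-j}.$$
Thus $\langle S-\omega^p,\Psi\rangle=b\int\mathcal K\wedge S(x)\wedge(R^+-R^-)(y)$. The form $\Omega+dd^c\phi$, taken off the diagonal, extends to a K\"ahler form on the blow-up. So
$$\pm\mathcal K\le C(1+|\phi|)(\Omega+dd^c\phi)^{k-1}.$$
The integral over $\{\phi>1-a\}$ is therefore at most $C+CaN_a(S)$ in modulus. On the complement, use $|\mathcal K|\le C|\phi|\dist(x,y)^{2-2k}$ and integrate first in the variable of the bounded form. This gives at most $Ce^aae^{-2a}$.
\end{proof}

\section{Deformation estimates for endomorphisms}\label{sD}

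In this section, $S$ is positive closed of bidimension $(q,q)$ and mass $1$. The constants do not depend on $S$.

Let $0\le\chi\le1$ be smooth, with compact support in an open set $U\subset\PP^k$. Assume that $\pm dd^c\chi$ and $d\chi\wedge d^c\chi$ are bounded by a K\"ahler form $\Theta$ on $\PP^k$ of mass at most $C$. Let $\Sigma:U\times\Delta_4\to\PP^k$ be induced by a holomorphic map $\widetilde\Sigma(z,s)$, homogeneous of degree $1$ in $z$, with $\widetilde\Sigma(z,0)=z$. Assume that for some $\eta\le1/8$ and all $1$-Lipschitz functions $\gamma$,
\begin{equation}\label{small}
\|\partial_s\widetilde\Sigma\|\le\eta\|z\|,\qquad|\langle L^n\delta_{\Sigma(x,s)}-L^n\delta_x,\gamma\rangle|\le\eta.
\end{equation}
Let $V$ be the cycle $\{f^n(y)=\Sigma(x,s)\}$ in $U\times\Delta_4\times\PP^k$, with its multiplicities. It is a ramified covering of $U\times\Delta_4$ of degree $d^{kn}$. Its slices $V_s$ all have dimension $k$, so they depend continuously on $s$ \cite{Ki}.

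\begin{lemma}\label{move}
Let $S$ be smooth and let $\Gamma$ be a smooth real $(q,q)$-form. On $\Delta_2$, the function
$$I(s)=d^{-(k-q)n}\int_{V_s}\chi(x)^{2q+4}S(x)\wedge\Gamma(y)$$
differs from a harmonic function by at most $A^n\|\Gamma\|_{\cali C^2}\,\eta^{1/2}$.
\end{lemma}
\begin{proof}
Write $\omega=d^{-n}(f^n)^*\omega+dd^c\varphi_n$, with $|\varphi_n|\le C$ and $\Lip(\varphi_n)\le A^n$. The direct image of $\omega_y$ from $V$ to $U\times\Delta_4$ is $(f^n)_*\omega+dd^cG$, where
$$G=d^{(k-1)n}\log\frac{\|\widetilde\Sigma\|}{\|z\|}+((f^n)_*\varphi_n)\circ\Sigma-(f^n)_*\varphi_n.$$
This function is continuous and vanishes for $s=0$. By \eqref{small} and \eqref{crude2},
\begin{equation}\label{osc}
|G(x,s)-G(x,s_0)|\le A^n\min(\eta,|s-s_0|^{1/A^n}).
\end{equation}
Put $\Lambda_0=\Theta+(f^n)_*\omega$ and $\Lambda=\Lambda_0+dd^cG$. Computing norms in the metric $\Theta+\omega_y$ gives
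$$\pm dd^c(\chi^{2q+4}\Gamma)\le C\|\Gamma\|_{\cali C^2}\chi^{2q+2}(\Theta+\omega_y)^{q+1}.$$
On each local sheet of $V$ we have $\Theta+\omega_y\le\Lambda$. Hence $\pm dd^cI\le A^n\|\Gamma\|_{\cali C^2}\,\nu$, where $\nu$ is the image on $\Delta_4$ of the measure $\chi^{2q+2}S\wedge\Lambda^{q+1}$.

Fix $|s_0|<2$ and $r\le1$. Put
$$G'=G(x,s_0),\qquad\Lambda'=\Lambda_0+dd^cG',\qquad\Lambda_1=\Lambda_0+r^{-2}dd^c|s|^2.$$
Let $\psi=\chi(x)\vartheta((s-s_0)/r)$, where $\vartheta$ is a cut-off function supported in $\Delta_2$ and equal to $1$ on $\Delta_1$. Then $\pm dd^c\psi^{2j}\le C\psi^{2j-2}\Lambda_1$ for $1\le j\le q+1$. The positive current $\Lambda'$ depends only on $x$, so $S\wedge\Lambda'^{q+1}=0$. Consequently
$$\int\psi^{2q+2}S\wedge\Lambda^{q+1}=\sum_{j=0}^q\int(G-G')\,dd^c\psi^{2q+2}\wedge S\wedge\Lambda^j\wedge\Lambda'^{q-j}.$$
Bound $G-G'$ by \eqref{osc} and $dd^c\psi^{2q+2}$ by $C\psi^{2q}\Lambda_1$. Then integrate by parts $q$ more times. Each step replaces a factor $\Lambda$ or $\Lambda'$ by $\Lambda_1$, lowers the exponent of $\psi$ by $2$, and costs a factor $C(1+\sup|G|)$. Finally, the mass of $S\wedge\Lambda_1^{q+1}$ on $\PP^k\times\{|s-s_0|<2r\}$ is at most $A^n$, by cohomology in $x$. We get
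$$\nu\{|s-s_0|<r\}\le A^n\min(\eta,r^{1/A^n})\le A^n\eta^{1/2}r^{1/(2A^n)}.$$
Integration against $dr/r$ bounds the logarithmic potential of $dd^cI|_{\Delta_2}$ as required.
\end{proof}

\begin{proposition}\label{terminal}
Let $X$ be irreducible and totally invariant, of dimension $l\ge q+p$, and let $\delta>1$. There is an analytic set $F\subsetneq X$ with these properties.
\begin{itemize}
\item[(i)] For $t\ge\tau\ge n+1$,
$$\int_{f^{-n}(X(A^nt)\setminus F(t))}L^nS\wedge\Gamma_q^\tau\le C\Big(\frac\delta d\Big)^n\frac t\tau+\frac{A^n}\tau.$$
\item[(ii)] If $X=\PP^k$, $t\ge n+1$ and $\Phi$ is smooth and positive, then with $a=C\delta^nt$,
$$\int_{f^{-n}(\PP^k\setminus F(t))}L^nS\wedge\Phi\le\langle L^nS^{(a)},\Phi\rangle+e^{-t}\|\Phi\|_{\cali C^2}.$$
\end{itemize}
\end{proposition}
\begin{proof}
Choose coordinates with $\pi[z:w]=[z]$. Let $F_0\subsetneq\PP^l$ be an analytic set containing $\pi(E_X)$, outside which $\pi|_X$ is an unramified covering. Put
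$$F=X\cap\pi^{-1}(F_0),\qquad t_1=A_1^nt,\qquad a=C_1\delta^nt,$$
with $A_1,C_1$ large. The function $\chi=\chi_{X,t_1}(1-\chi_{F,t})$ equals $1$ on $X(Ct_1)\setminus F(t)$. It has compact support in $U=X(t_1)\setminus\overline{F(Ct)}$. We prove the estimates with the smooth weight $\chi^{2q+4}\circ f^n$ on the left. By continuity of $L$, we may then assume that $S$ is smooth.

Let $x=[z:w]\in U$. By Lojasiewicz's inequality, $X$ splits over the ball of radius $e^{-Ct}$ about $[z]$ into graphs which are $e^{-Ct}$-separated and have slopes at most $e^{Ct}$. For $A_1$ large, exactly one of them, $w=w_0(z)$, satisfies $\|w-w_0(z)\|\le e^{-t_1/2}\|z\|$. This choice of graph is locally constant in $x$. For $\xi$ in the support of $\rho$, we can thus define
$$\widetilde\Sigma(z,w,s)=\big(z_s,\ w_0(z_s)+(1-s)(w-w_0(z))\big),\qquad z_s=(1+se^{-a}\xi)z.$$
The point $\Sigma(x,s)$ is within $Ce^{-t_1/2}$ of $[z_s:w_0(z_s)]$. These last points form a disc in the regular part of $X$. The disc avoids $E_X(Ct)$, and its projection has diameter at most $Ce^{-a}$. By \eqref{crude2} and Corollary \ref{fine}, condition \eqref{small} holds with $\eta=e^{-C_2t}$, where $C_2$ is as large as we like if $A_1,C_1$ are large. So the error in Lemma \ref{move} can be made smaller than $e^{-t}/4$, both for $\Gamma=\Gamma_q^\tau$ and for $\Gamma=\Phi/\|\Phi\|_{\cali C^2}$.

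We have $I\ge0$, and $I(0)$ is the weighted integral we want to bound. If $X=\PP^k$, then $I(s)\le\langle L^n(\sigma_{se^{-a}\xi})_*S,\Gamma\rangle$. The mean value property on $|s|=1$ and integration in $\xi$ give (ii).

For (i), Harnack's inequality gives $I(0)\le3I(1)+Ce^{-t}$. The current $Q=\pi_*S$, defined by blowing up the center of $\pi$, is a smooth positive closed form of mass $1$ on $\PP^l$. The map $\Sigma_1=\Sigma(\cdot,1)$ is a submersion to $X\setminus F$, and $\pi\circ\Sigma_1=\sigma_{e^{-a}\xi}\circ\pi$. Therefore
$$(\Sigma_1)_*(\chi^{2q+4}S)\le\pi^*(\sigma_{e^{-a}\xi})_*Q$$
as forms on $X\setminus F$. The cycle $V_1$ has multiplicity $d^{(k-l)n}$. It follows that
$$\int I(1)\,d\rho(\xi)\le\langle Q^{(a)},\Psi\rangle,\qquad\Psi=d^{-(l-q)n}(\pi\circ f^n)_*([X]\wedge\Gamma_q^\tau).$$
By Lemma \ref{gamma}(i), $dd^c\Psi$ is a difference of positive closed currents of mass $C/(\tau d^n)$. Lemma \ref{green}, applied on $\PP^l$ in bidegree $(l-q,l-q)$, gives
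$$\langle Q^{(a)},\Psi\rangle\le\langle\omega^{l-q},\Psi\rangle+Ca/(\tau d^n).$$
Since $(\pi\circ f^n)^*\omega\le A^n\omega$ on $X$, the first term on the right is at most $A^n/\tau$ by Lemma \ref{gamma}(iii).
\end{proof}

\section{Exceptional sets}\label{sE}

Let $\cali E_l$ be the union of the elements of $\cali X$ of dimension at most $l$. For $S$ positive closed of bidimension $(q,q)$, with $q\le k-p$, define
$$c_t(S)=\sup\int_{\cali E_{r+p-1}(t)}S\wedge\Theta_1\wedge\dots\wedge\Theta_{q-r}\wedge T^r,$$
the supremum being over $0\le r\le q$ and $\Theta_j\in\cali T_t$. For $M\ge1$ we have $\omega+dd^cv\le M(\omega+dd^cv/M)$. Hence
\begin{equation}\label{inherit}
c_t(S\wedge\Theta)\le Mc_t(S)\qquad\text{for }\Theta\in\cali T_{Mt}.
\end{equation}

\begin{lemma}\label{hyp}
In each case of Theorem \ref{thA}, $c_t(S)=O(1/t)$.
\end{lemma}
\begin{proof}
In case (c), $c_t(S)=0$. Otherwise, fix $X\in\cali X$ of dimension $l\le r+p-1$ and put $S'=S\wedge\Theta_1\wedge\dots\wedge\Theta_{q-r}$. Let $\omega'$ be $\omega$ or $\pi_X^*\omega$. Near $X$, the current $T-\omega'$ has a bounded potential. For large $t$, integration by parts against $\chi_{X,t}$ gives
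$$\int_{X(Ct)}S'\wedge T^r\le\int_{X(t)}S'\wedge\omega'^r+C/t.$$
So we can replace $T$ by $\omega'$. As in \eqref{inherit}, changing $t$ by a constant factor is harmless.

In case (a), $S'$ is supported in $H$. We have $H\cap X(Ct)\subset(H\cap X)(t)$, and $H\cap X$ is empty or of dimension less than $r$. We conclude by \eqref{thin}.

In case (b), write $S=\omega+dd^cu$ with $u\le0$. Since $X$ contains a minimal element of $\cali X$, the function $u$ is integrable on $X$. As $T\in\cali T_t$ for large $t$, we can assume $r=l$. Take $\omega'=\pi_X^*\omega$ and slice by the fibers of $\pi_X$. By \eqref{crude}, a fiber meets $X(Ct)$ inside the balls of radius $e^{-t}$ centered at its points $x\in X$.

Use coordinates $z\in\mathbb C^{k-l}$ on the fiber, centered at $x$, and local potentials $|v_j|\le2t$ of $\Theta_j$. The function $\max(v_j-10t,12\log\|z\|)$ equals $v_j-10t$ for $\|z\|<e^{-t}$, and equals $12\log\|z\|$ near $\|z\|=e^{-t/2}$. By Stokes' theorem and the Lelong--Jensen formula, the mass of the slice of $S'$ in the small ball is at most
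$$C\int_{\|z\|<e^{-t/2}}S\wedge(dd^c\log\|z\|)^{k-l-1}\le C\,\frac{1+|u(x)|}t.$$
It remains to integrate over $x\in X$.
\end{proof}

The family $\cali X$ is the same for all iterates of $f$, and its elements are totally invariant under some iterate. Moreover, $\Theta\le f^*f_*\Theta$ and $f^*T=dT$ give $c_{At}(LS)\le Cc_t(S)$. So the condition $c_t(S)=O(1/t)$ is preserved by $L$, and we are free to replace $f$ by an iterate. \emph{Until the end of Section \ref{sA}, each element of $\cali X$ is assumed totally invariant.}

\begin{lemma}\label{escape}
Let $X\in\cali X$ have dimension $l\ge1$ and let $F\subsetneq X$ be analytic. There is $\theta_0<1$ such that, for $t\ge d^n$ and $x\in X(A^nt)\setminus\cali E_{l-1}(t)$,
$$L^n\delta_x(F(Ct))\le C\theta_0^n.$$
\end{lemma}
\begin{proof}
We may assume $F\neq\varnothing$. The function $\gamma=\min(1,|u_F|/t)$ is $e^{Ct}$-Lipschitz and equals $1$ on $F(Ct)$. We bound $\langle L^n\delta_x,\gamma\rangle$. By \eqref{crude2}, we can assume that $x\in X\setminus\cali E_{l-1}(t+1)$. Let $E=E_X$ be given by Lemma \ref{loja} for $\delta=\sqrt d$.

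The sets $Z_j=\{x':f^{-j}(x')\subset E\}$ are analytic, because $f$ is open. They decrease, so $Z_j=Z$ for all $j\ge n_0$, for some $n_0\ge1$. We have $f^{-1}(Z)\subset Z$. The sequence $f^{-j}(Z)$ is stationary and $f$ is onto, so $Z$ is totally invariant. Thus $Z\subset\cali E_{l-1}$. Apply Lojasiewicz's inequality to $x'\mapsto\max\{\dist(y,E):f^{n_0}(y)=x'\}$. It shows that each $x'\notin\cali E_{l-1}(t')$ has a preimage under $f^{n_0}$ outside $E(Ct')$.

Follow a random backward orbit of $x$, with preimages weighted by their multiplicities. Since $f$ is Lipschitz and $t\ge n$, the orbit stays outside $\cali E_{l-1}(C_1t)$ up to time $n$. In each block of $n_0$ steps, it lands outside $E(C_2t)$ with conditional probability at least $d^{-kn_0}$. It then remains outside $E(C_3t)$ up to time $n$. So $L^{\lfloor n/2\rfloor}\delta_x(E(C_3t))$ is exponentially small. It is now enough to prove that
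\begin{equation}\label{esc2}
\langle L^n\delta_x,\gamma\rangle\le C(\delta/d)^n\qquad\text{for }x\in X\setminus E(C_3t),\ t\ge d^n,
\end{equation}
and to apply this to the remaining steps.

Let $G=\pi\circ g^n$. On $\widetilde X$, write $\omega=d^{-n}G^*\omega+dd^c\varphi$ with $-C\le\varphi\le0$. The function $v=d^{-ln}G_*(u_F+\varphi)\le0$ on $\PP^l$ satisfies $dd^cv\ge-Cd^{-n}\omega$. By the Chern--Levine--Nirenberg inequality,
$$\int|v|\,\omega^l=\int_X|u_F+\varphi|\,(\omega-dd^c\varphi)^l\le C.$$
The maximum of an $\omega$-psh function on a ball of radius $e^{-a}$ is within $Ca$ of its global maximum. So the ball of radius $e^{-a}$ about $\pi(x)$ contains a point $b$ with $|v(b)|\le C+Cd^{-n}a$. Take $a=C\delta^nt$. Choose $x'$ over $b$ in the same component as $x$ of the preimage of this ball in $\widetilde X$. Then
$$\langle L^n\delta_{x'},\gamma\rangle\le|v(b)|/t\le C(\delta/d)^n.$$
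Corollary \ref{fine}, applied with a large multiple of $t$, gives \eqref{esc2}.
\end{proof}

\section{Equidistribution speed}\label{sA}

We begin with the decay of densities.

\begin{proposition}\label{density}
For $0\le q\le k-p$ there are $\theta_q<1$ and $A_q>1$ such that every positive closed current $S$ of bidimension $(q,q)$ and mass $1$ satisfies
$$N_\tau(L^mS)\le C\theta_q^m+A_q^m\,c_t(S)\qquad\text{for }t\ge1,\ \tau\ge A_q^mt,$$
with $C$ independent of $S$.
\end{proposition}
\begin{proof}
We argue by induction on $q$. The case $q=0$ is included, since the terms involving $\Gamma_{-1}^\tau$ vanish; put $\theta_{-1}=1/d$ and $A_{-1}=2$. We may assume that $m$ is large. Call a quantity \emph{negligible} if it is at most $C\theta^m+A^mc_t(S)$, with $\theta<1$, $A$ and $C$ independent of $S,R,m,t$.

\smallskip\noindent\emph{Scales.} Choose $\lambda>1$ with $d\theta_{q-1}<\lambda<d$, then $\delta>1$ with $\delta\lambda<d$, then $0<\epsilon<1$ with
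\begin{equation}\label{choice}
d^{1+k\epsilon}\theta_{q-1}<\lambda,\qquad(\delta/d)^{1-\epsilon}\lambda<1.
\end{equation}
For this $\delta$, fix the set $F\subset X$ of Proposition \ref{terminal} for each $X\in\cali X$ of dimension at least $q+p$. Let $B\ge A_{q-1}$ be large compared with all constants attached to these sets. Put $m'=\lfloor\epsilon m\rfloor$, $n=m-m'$, and
$$\tau_l=B^{(l+1)m}t,\qquad t_l=\lambda^m\tau_{l+1},\qquad\mu_l=L^mS\wedge\Gamma_q^{\tau_l}.$$
We show by induction on $l$, for $q+p\le l\le k$, that
$$M_l=\mu_l\big(f^{-m}(\cali E_l(t_l))\big)$$
is negligible. Since $M_k$ is the total mass of $\mu_k$, the proposition will follow from the last assertion of Lemma \ref{gamma}.

\smallskip\noindent\emph{Cost of a cut-off.} Let $\chi$ be a product of at most three functions $\chi_{Y,s}\circ f^j$ or $1-\chi_{Y,s}\circ f^j$. Here $j\in\{n,m\}$, $t_{l-1}\le s\le t_k$, and $Y$ is one of the sets $X$, $F$, $\cali E_{l-1}$. We have $(f^n)^*\Theta\le(f^m)^*(f^{m'})_*\Theta$ for positive $\Theta$. So Lemma \ref{cut} provides $\Theta\in\cali T_{A^mt}$ with
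$$\pm dd^c\chi\wedge L^mS\le C\,\frac{d^{m+km'}}{t_{l-1}}\,L^m(S\wedge\Theta).$$
For $\tau\in\{\tau_{l-1},\tau_l\}$, it follows that
$$\Big|\int\chi\,L^mS\wedge\tau dd^c\Gamma_{q-1}^\tau\Big|\le C\,\frac{d^{m+km'}}{\lambda^m}\,N_\tau(L^m(S\wedge\Theta)).$$
This is negligible by the induction on $q$, \eqref{inherit} and \eqref{choice}. Since $\omega-T$ has a bounded potential, we also have
$$\Big|\int\chi\,L^mS\wedge(\omega^q-T^q)\Big|\le Cd^{m+km'}/t_{l-1},$$
which is negligible. By Lemma \ref{gamma}(i) and (ii), up to negligible terms,
\begin{align}
\int\chi\,d\mu_l&\le C\int\chi\,L^m(S\wedge T^q),\label{f1}\\
\int\chi\,d\mu_l&\le C\int\chi\,d\mu_{l-1}.\label{f2}
\end{align}
We now split $M_l$ into three parts.

\smallskip\noindent\emph{Near smaller totally invariant sets.} Take $\chi=\chi_{\cali E_{l-1},t_{l-1}}\circ f^m$. If $l=q+p$, the right side of \eqref{f1} is at most $Cc_t(S)$. If $l>q+p$, the right side of \eqref{f2} is at most $CM_{l-1}$. In both cases $\mu_l(f^{-m}(\cali E_{l-1}(s)))$ is negligible, where $s=Ct_{l-1}$. It remains to treat, for each $X\in\cali X$ of dimension $l$, the set
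$$W=f^{-m}\big(X(t_l)\setminus\cali E_{l-1}(s)\big).$$

\smallskip\noindent\emph{Near $F$.} Let $s'$ be a large constant multiple of $s$, and take
$$\chi=\big(\chi_{X,t_l/C}\,(1-\chi_{\cali E_{l-1},s})\big)\circ f^m\cdot\chi_{F,s'}\circ f^n.$$
It equals $1$ on $W\cap f^{-n}(F(Cs'))$. As $S\wedge T^q$ is a probability measure, the integral on the right of \eqref{f1} is at most
$$\sup\big\{L^{m'}\delta_x(F(s')):\ x\in X(t_l/C)\setminus\cali E_{l-1}(Cs)\big\}.$$
Since $t_l=B^mt_{l-1}$ and $B$ is large, Lemma \ref{escape} bounds this by $C\theta_0^{m'}$, which is negligible.

\smallskip\noindent\emph{Away from $F$.} The rest of $W$ is mapped by $f^n$ into $X(t_l/A^{m'})\setminus F(Cs')$. Apply Proposition \ref{terminal}(i) to $L^{m'}S$, with $\tau_l$ and $Cs'$ in place of $\tau$ and $t$. This is allowed because $B$ is large. The remaining mass is at most
$$C(\delta/d)^n\lambda^m+A^n/\tau_l,$$
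where $A$ does not depend on $B$. This is negligible by \eqref{choice}.
\end{proof}

By Lemma \ref{hyp}, Theorem \ref{thA} is contained in the next result.

\begin{theorem}\label{general}
There is $\theta<1$, depending only on $f$, with the following property. If $S$ is a positive closed $(p,p)$-current of mass $1$ with $c_t(S)\le M/t$ for all $t\ge1$, then
$$|\langle L^nS-T^p,\Phi\rangle|\le C\|\Phi\|_{\cali C^2}\,\theta^n,$$
where $C$ depends only on $f$ and $M$.
\end{theorem}
\begin{proof}
Let $q=k-p$. Proposition \ref{density} with $t=A_q^{2m}$ gives $\theta_*<1$, depending only on $f$, such that
\begin{equation}\label{Nsmall}
N_\tau(L^mS)\le C\theta_*^m\qquad\text{for }\tau\ge A_q^{3m}.
\end{equation}
Fix an integer $J$ with $d^J\ge A_q^3$, and then $\delta>1$ with $\delta^{2J}\theta_*<1$. Let $F$ be given by Proposition \ref{terminal} for $X=\PP^k$ and this $\delta$. Every large integer can be written $m+n$ with $Jm\le n\le Jm+J$. Put $S'=L^mS$ and $t=(\delta d)^n$. Let $\Phi$ be smooth and positive, with $\|\Phi\|_{\cali C^2}\le1$.

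Integrate by parts against $\chi_{F,t}\circ f^n$ and apply Lemma \ref{escape} to $\PP^k$. We get
\begin{align*}
\int_{f^{-n}(F(Ct))}L^nS'\wedge\omega^q&\le L^m(S\wedge T^q)(F(t))+Cd^n/t\\
&\le C\theta_0^m+c_{t/C}(S)+C\delta^{-n}.
\end{align*}
By Proposition \ref{terminal}(ii), the integral of $L^nS'\wedge\Phi$ over the complement is at most $\langle S',\Psi\rangle+e^{-t}$, where
$$\Psi=d^{-pn}\int\sigma_{e^{-a}\xi}^*(f^n)_*\Phi\,d\rho(\xi),\qquad a=C\delta^nt=C\delta^{2n}d^n.$$
We have $dd^c\Psi=Cd^{-n}(R^+-R^-)$, with $R^\pm$ smooth positive closed of mass $1$ and $\|R^\pm\|_\infty\le e^{Ca}$. Since $a\ge A_q^{3m}$, Lemma \ref{green} and \eqref{Nsmall} give
$$|\langle S'-\omega^p,\Psi\rangle|\le Cd^{-n}+C\delta^{2n}\theta_*^m.$$
The currents $(\sigma_{e^{-a}\xi})_*\omega-T$ have uniformly bounded potentials. Therefore $\langle\omega^p,\Psi\rangle=\langle T^p,\Phi\rangle+O(d^{-n})$. Altogether,
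$$\langle L^{m+n}S-T^p,\Phi\rangle\le C\big(\theta_0^m+\delta^{-n}+(\delta^{2J}\theta_*)^m\big).$$
For a real form $\Phi$, apply this to the positive forms $C\omega^q\pm\Phi$. The currents $L^{m+n}S$ and $T^p$ have the same mass, so we obtain the bound with both signs.
\end{proof}

\section{Nearly optimal speed}\label{sB}

This section proves Theorem \ref{thB}. Here $f$ is not replaced by an iterate. Fix $\delta>1$. We construct a family $\cali B$ by decreasing dimension, starting from $\PP^k$. The first rule below follows \cite[\S5]{Ta}. The second lets us pass from a member to a larger, possibly singular, one.

For each member $Y$, add the components of the set $E_Y$ of Lemma \ref{loja}, applied to an iterate which fixes $Y$.

For each pair of members $Y'\subsetneq Y$, let $r$ be a common period. Let $W$ be the set of $y'\in Y'$ such that $(y',y')$ lies in the closure of
$$\{(x',x)\in Y'\times Y:\ x\ne x',\ \pi_Y(x)=\pi_Y(x')\}.$$
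This closure has dimension at most $\dim Y'$ and no component in the diagonal, so $W$ is a proper analytic subset of $Y'$. Add the components of the largest analytic set $Z\subset W$ with $f^r(Z)=Z$. By Noetherianity, $Z=f^{Nr}(\bigcap_{j=0}^Nf^{-jr}(W))$ for large $N$. Lojasiewicz's inequality then gives, for $y'\in Y'$ and $t\ge1$:
\begin{equation}\label{alt}
\text{either }f^{jr}(y')\notin W(Ct)\text{ for some }0\le j\le N,\text{ or }f^{Nr}(y')\in Z(t).
\end{equation}

With each member, add also its forward images. Both rules lower the dimension, so $\cali B$ is a finite family of periodic irreducible sets. By \eqref{crude}, Lemma \ref{loja} holds for the lift of $f^n:Y\to f^n(Y)$ for every $n$, with $E=E_{f^n(Y)}$.

Let $H$ meet each member properly. Take $p$ generic polynomials of a common large degree which vanish on $H$. Their zero set $H'\supset H$ has pure codimension $p$ and also meets each member properly. Put $\ell_n=(n+1)\delta^n$.

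\begin{proposition}\label{strong}
There is an integer $b$, depending only on $k$, such that
$$f^{-n}\big(H'(C\ell_n^b\,t)\big)\subset(f^{-n}(H'))(t)\qquad\text{for all }n,t\ge1.$$
\end{proposition}
\begin{proof}
By compactness, we can work near a point $x_0\in H'$. There, $H'$ is the zero set of a Lipschitz holomorphic map $h:U\to\mathbb C^p$. Let $Y\in\cali B$ and $y\in\widetilde Y$. An \emph{$a$-section} of $h\circ f^n$ at $y$ is a holomorphic map $z:D\to\widetilde Y$, with $D$ normal and connected, such that:
\begin{itemize}
\item $z(D)$ contains $y$, lies in a coordinate ball of fixed small radius, and is mapped into $U$ by $f^n$;
\item $h\circ f^n\circ z$ is a ramified covering of degree at most $a$ onto the ball of center $h(f^n(y))$ and radius $e^{-a}$.
\end{itemize}
By Lemma \ref{schwarz}, an $a$-section can be \emph{shrunk} to a $Ca^2t$-section with $\diam z(D)\le e^{-t}$.

\smallskip\noindent\emph{Claim.} For each $l$ there are a neighborhood $U_l$ of $x_0$ and a bound $a_l=C\ell_n^{b_l}$, with $b_l$ depending only on $l$, such that an $a_l$-section exists whenever $\dim Y\le l$ and $f^n(y)\in U_l$.

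\smallskip
The claim for $Y=\PP^k$ implies the proposition. Indeed, shrink the section to diameter less than $e^{-t}$. If $\|h(f^n(y))\|<\exp(-Ca_k^2t)$, then $h\circ f^n$ has a zero on it.

For $l<p$ the claim is vacuous, since members of that dimension miss $x_0$. Assume it in dimensions less than $l$, and let $\dim Y=l$. Take $U_l\Subset U_{l-1}$ small. Define successively $t_{-1}=C\ell_n$ and $t_i=Ca_i^2t_{i-1}$ for $0\le i<l$, with large constants. Put $Y_j=f^j(Y)$, and let $y_j\in\widetilde Y_j$ be the orbit of $y$. Let $j_0$ be the first time $j\le n$ at which $y_j\in Y'(t_{\dim Y'})$ for some member $Y'\subsetneq Y_j$. Put $j_0=n$ if there is none.

\smallskip\noindent\emph{Step 1.} We find $j\le n$ with $j_0\le j\le j_0+C$ and a $t_{l-1}$-section of $h\circ f^{n-j}$ at $y_j$.

If $n-j_0\le C$, take $j=n$. Since $H'$ meets $Y_n$ properly, $h$ and $l-p$ generic coordinates define a ramified covering near each point of $\widetilde Y_n$ over $x_0$. Fix these $l-p$ coordinates at their values at $y_n$, and normalize a component through $y_n$. This gives a section of bounded degree over a ball of fixed radius.

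Otherwise, let $i=\dim Y'$. Apply \eqref{alt} with $t=2t_{i-1}$ to a point of $Y'$ nearest to $y_{j_0}$. In the second alternative $y_{j_0+Nr}\in Z(t_{i-1})$, and we start again with a component of $Z$. This happens at most $k$ times. We end with a time $j\le j_0+C$, a member $Y'\subsetneq Y_j$ of some dimension $i$, and a point
$$y'\in Y'\setminus W(Ct_{i-1}),\qquad\dist(y',y_j)\le e^{-t_i/2}.$$
Then $f^{n-j}(y')\in U_i$, so there is an $a_i$-section $z':D\to\widetilde{Y'}$ of $h\circ f^{n-j}$ at a lift of $y'$. Shrink it to an $a'$-section, with $a'=Ca_i^2t_{i-1}$, which avoids $W(2Ct_{i-1})$ and whose image under $f^{n-j}$ lies well inside $U$. Write $\pi=\pi_{Y_j}$. By Lojasiewicz's inequality, each point of $z'(D)$ is at distance at least $e^{-Ct_{i-1}}$ from the other points of its $\pi$-fiber in $Y_j$.

Let $\sigma$ be an automorphism of $\PP^l$, within $Ce^{-t_i/2}$ of the identity, which sends $\pi(y')$ to $\pi(y_j)$. Let $D_1$ be the normalization of an irreducible component of
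$$\{(\zeta,z)\in D\times\widetilde Y_j:\ \pi(z)=\sigma\pi z'(\zeta)\}$$
through a point with $z'(\zeta)=y'$ and $z=y_j$. As $\pi$ is finite and open, $D_1$ is a ramified covering of $D$ of bounded degree. By \eqref{crude}, $z$ is always within $Ce^{-t_i/C}$ of the fiber of $z'(\zeta)$. This is much less than the separation above. Since $D_1$ is connected, $z$ stays within $Ce^{-t_i/C}$ of $z'(\zeta)$ itself. Thus, if the constant in $t_i$ is large, $h\circ f^{n-j}\circ z$ and $h\circ f^{n-j}\circ z'$ differ by less than $e^{-a'}/10$ on $D_1$. By Rouch\'e's theorem, the first map is a ramified covering of degree at most $Ca'$ over the ball of center $h(y_n)$ and radius $e^{-a'}/2$. Restricting it gives the required section.

\smallskip\noindent\emph{Step 2.} Shrink this section to diameter $\exp(-C\delta^nt_{l-1})$. Form its fiber product with the finite open map $\widetilde Y\to\widetilde Y_j$, and normalize a component through $y$. Let $K\subset\widetilde Y$ be the image of that component. If $j_0>1$, then $y_{j_0-1}\notin E_{Y_{j_0-1}}(t_{l-1})$ by the choice of $j_0$. Apply \eqref{crude} to the last iterates, whose number is bounded, and Lemma \ref{loja} to the first $j_0-1$. We find that $K$ is small and that the degree is multiplied by at most $C\delta^n$. This proves the claim with $a_l=C\ell_n^2t_{l-1}^3$.
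\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
Choose $\delta$ with $\delta^b<\lambda$ and put $\cali B_\lambda=\cali B$. Let $S=[H]/\deg H$, $q=k-p$ and $\|\Phi\|_{\cali C^2}\le1$. Take $t=C_0n$ and $a=C\ell_n^bt$, with large constants. Then $a\le C\lambda^n$. For $\xi$ in the support of $\rho$, consider the continuous function
$$I(s)=\langle L^n(\sigma_{se^{-a}\xi})_*S,\Phi\rangle.$$
As $s$ varies, the sets $\sigma_{s\xi}(H)$ sweep out a cycle $Z_\xi$ of dimension $q+1$, possibly zero, of degree at most $(q+1)\deg H$. The measure $dd^cI$ is the fiber integral of $dd^c\Phi$. So for $r\le1$, its total variation on $\Delta_r$ is at most $C$ times the mass of $(f^n)^*[Z_\xi]$ in $f^{-n}(H'(a-\log r-C))$. By Proposition \ref{strong} and \eqref{thin}, this is at most
$$A^ne^{-2t}\,r^{1/(C\ell_n^b)}.$$
Apply Jensen's formula on the unit disc and integrate in $\xi$. For $C_0$ large, we get
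$$|\langle L^nS-L^nS^{(a)},\Phi\rangle|\le CA^n\ell_n^b\,e^{-2t}\le Cd^{-n}.$$
Lemma \ref{green}, applied to $S^{(a)}$ and $\Psi=d^{-pn}(f^n)_*\Phi$, gives
$$|\langle L^nS^{(a)}-L^n\omega^p,\Phi\rangle|\le Cad^{-n}\le C(\lambda/d)^n.$$
Since $|\langle L^n\omega^p-T^p,\Phi\rangle|\le Cd^{-n}$, the theorem follows.
\end{proof}

\end{document}
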